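\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\artanh}{artanh}

\title{Sequentially Audited Balancing: Weights that reduce efficient estimation of causal effects to regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To weight an observational study well, an investigator must know which functions of the covariates to balance. What the investigator usually has instead is a regression algorithm that predicts well. This paper shows that the algorithm is enough. Sequentially Audited Balancing (SAB) assigns weights one unit at a time so that the algorithm, refit to synthetic labels, cannot predict the imbalance. We assume no function class, complexity bound, or stability property. We assume that, whatever the labels, the algorithm's cross-validated or online squared error exceeds that of the true outcome regression by at most $e$, and that a pilot fit has squared error at most $e$. SAB then estimates the average treatment effect on the treated with error $O(n^{-1/2}+e)$, for every propensity score bounded away from one. It uses polynomially many fits, or one pass if the algorithm is online. Given a second algorithm for the propensity score, SAB replaces the product of two errors in double machine learning by the smaller of their squares, without being told which is smaller. Efficient inference thus needs the rate $o(n^{-1/4})$ for either function and only consistency for the other. We extend the bound to misspecified algorithms and prove that it is minimax optimal. If the algorithm is only known to have excess risk $e$ on independent samples, the rate becomes $n^{-1/2}+e^{3/4}$, and the exponent $3/4$ is sharp.
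\end{abstract}

\section{Introduction}

An analyst who wants the effect of a treatment $D$ on an outcome $Y$ will often reweight the controls until they resemble the treated units on covariates $X$ (e.g., Hainmueller, 2012; Zubizarreta, 2015). With many covariates, some imbalance must remain. Only one function of $X$ matters for bias, namely $f_0(X)=\E(Y\mid X,D=0)$, but it is unknown. Wainstein and Bai (2022) therefore propose Targeted Function Balancing (TFB), which lets a fitted regression and its estimated variance decide what to balance. Their aim is that an investigator who can model the outcome, by any method, should not have to solve a second problem to obtain good weights. They support this with experiments and leave its asymptotic justification open.

Existing theory gives no such assurance for a general regression method. Suppose fits of $f_0$ and of the propensity score have root mean squared errors $r_f$ and $r_\pi$. Double machine learning (DML) has error of order $n^{-1/2}+r_fr_\pi$ (Chernozhukov et al., 2018). No estimator can do better from these two error bounds alone (Balakrishnan et al., 2023; Jin and Syrgkanis, 2024). Without a good propensity model, the outcome error therefore enters at first order. Methods that remove it need an explicit function class of small complexity over which to balance.

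We show that the ability to \emph{rerun} the regression algorithm can replace that class. Our method, Sequentially Audited Balancing (SAB), encodes each unit's contribution to the imbalance as a random sign. Under the true inverse propensity weights these signs are fair coin flips. If the weights leave the unfitted part of $f_0$ imbalanced, a good learner can predict the signs. SAB chooses each weight to steer the signs away from being predictable.

We prove three results. First, an outcome learner alone suffices (Theorem~\ref{thm:one}). Its errors enter only through their squares, uniformly over propensity scores, and the variance of SAB is at most the semiparametric efficiency bound under homoscedasticity. Second, with a learner for each function, a single estimator has error of order
\begin{equation}\label{eq:rate}
n^{-1/2}+\min\{e_f+a_fr_\pi,\ e_\pi+a_\pi r_f\}.
\end{equation}
Here $e$ is a learner's regret, $a$ is its approximation error, and $r^2=a^2+e$ (Theorem~\ref{thm:two}). For correctly specified learners this is $n^{-1/2}+\min(r_f^2,r_\pi^2)$. The estimator needs none of these quantities, and its bound is never worse in order than that of DML. Third, \eqref{eq:rate} is optimal for all values of the four errors. The weaker and more familiar guarantee of small excess risk on independent samples leads to the exponent $3/4$, which is also optimal (Theorem~\ref{thm:lower}).

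The closest work is that of Gu et al.\ (2026) and Gu (2026), which builds on minimax balancing (Kallus, 2020; Hirshberg and Wager, 2021) and on results for sparse models (Athey et al., 2018; Bradic et al., 2019). They identify a learner with a hypothesis class of small local Rademacher complexity, and solve a minimax program over differences of its members. For one class shared by both functions, Gu (2026) obtains the optimal rate $n^{-1/2}+a_fa_\pi+e$ in the partial linear model, which is \eqref{eq:rate} with $e_f=e_\pi=e$. That estimator chooses between two branches by comparing $a_f$ with $a_\pi$, and tunes a penalty to the error levels. Gu also gives extensions to two classes and to average treatment effects. The form of the rate, the quadratic offset in the balance criterion, and the idea of staying near the pilot weights are due to these papers. What is new here is that a guarantee on \emph{prediction error} suffices. The learner may output arbitrary functions, the estimator only calls it, and one untuned procedure covers both branches. Cross-balancing (Jin and Zubizarreta, 2025) also accepts arbitrary learners, but its efficiency theorem for learned features requires the rate $o(n^{-1/4})$ for both functions. Our reduction is in the spirit of the one from contextual bandits to regression by Foster and Rakhlin (2020).

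Section~\ref{sec:background} sets up the problem and Section~\ref{sec:motivation} motivates SAB. Section~\ref{sec:framework} defines it and states the results, Section~\ref{sec:application} applies them to specific learners, and Section~\ref{sec:conclusion} concludes. All proofs are in the Appendix.

\section{Background}\label{sec:background}

\subsection{Notation and assumptions}

\paragraph{Notation.} We observe independent copies $(X_i,D_i,Y_i)$, $i=1,\dots,n$, of $(X,D,Y)$, with $n$ even and $D\in\{0,1\}$. The covariate space is arbitrary. Let $\pi(X)=P(D=1\mid X)$, $\gamma=\pi/(1-\pi)$, $p=P(D=1)$, and $n_1=\sum_iD_i$. A subscript $i$ on a function means evaluation at $X_i$. We write $\|Z\|=(\E Z^2)^{1/2}$ for a random variable, $\|k\|=\|k(X)\|$ for a function, and $x_+=\max(x,0)$.

\paragraph{Assumptions.} Fix a known $\kappa\in(0,1/4]$ and let $\Gamma=(1-\kappa)/\kappa$. Constants $C$ depend only on $\kappa$.

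\begin{assumption}[Ignorability and overlap]\label{as:overlap}
$Y=Y(D)\in[0,1]$, the potential outcome $Y(0)$ is independent of $D$ given $X$, $\pi\le1-\kappa$, and $p\ge\kappa$.
\end{assumption}

\begin{assumption}[Pilot fits]\label{as:pilot}
Functions $\hat f$ and $\hat\pi$, with values in $[0,1]$ and $[0,1-\kappa]$, satisfy $\|\hat f-f_0\|\le r_f$ and $\|\hat\pi-\pi\|\le r_\pi$.
\end{assumption}

The pilots come from a separate sample, on which we condition. Let $\hat\gamma=\hat\pi/(1-\hat\pi)$.

\paragraph{Estimands and estimators.} The average treatment effect on the treated (ATT) is $\tau=\E[Y-f_0(X)\mid D=1]$. For weights $w_i\in[0,\Gamma]$, define the augmented weighting estimator
\begin{equation}\label{eq:est}
\hat\tau=\frac1{n_1}\sum_{i=1}^nu_i(Y_i-\hat f_i),\qquad u_i=D_i-(1-D_i)w_i .
\end{equation}
We truncate $\hat\tau$ to $[-1,1]$ and set it to zero if $n_1=0$. DML uses $w_i=\hat\gamma_i$. With
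\[
\varphi=\{D-(1-D)\gamma(X)\}\{Y-f_0(X)\}-D\tau,
\]
the semiparametric efficiency bound is $\E\varphi^2/p^2$ (Hahn, 1998).

\subsection{Black-box learners}

A learner is any regression algorithm that accepts labels in $[-1,2]$ and predicts in that interval. We compare it with a function $k_*$ taking values in $[0,1]$, which is used only in the analysis.

\begin{assumption}[Prediction guarantee]\label{as:learner}
The learner has regret $e$ against $k_*$ in one of the following senses.
\begin{itemize}
\item[(a)] \emph{Cross-validated.} On every data set of $n$ pairs, train on a uniformly random half. The expected mean squared error on the other half is at most that of $k_*$ on the whole data set, plus $e$.
\item[(b)] \emph{Online.} On every sequence of $n$ pairs, the learner deterministically predicts each label from its covariate and the earlier pairs. Its mean squared error is at most that of $k_*$, plus $e$.
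\item[(c)] \emph{Independent samples.} For every distribution of pairs, train on $n$ independent draws. The expected squared error on a new draw is at most that of $k_*$, plus $e$.
\end{itemize}
Set $\alpha=1$ in cases (a) and (b), and $\alpha=3/4$ in case (c).
\end{assumption}

We suppose that the outcome learner has regret $e_f$ against some $f_*$ with $\|f_*-f_0\|\le a_f$. A propensity learner, when used, has regret $e_\pi$ against some $\pi_*$ with $\|\pi_*-\pi\|\le a_\pi$. All error levels lie in $[0,1]$. With $\alpha_f$ and $\alpha_\pi$ the two learners' exponents, define
\[
\delta_f=(e_f+r_f^2+1/n)^{\alpha_f},\qquad\delta_\pi=(e_\pi+r_\pi^2+1/n)^{\alpha_\pi}.
\]

Assumption~\ref{as:learner} is an oracle inequality with leading constant one. It concerns labels that need not come from $k_*$, and something of this kind is necessary. A learner required to be accurate only on the real data could ignore its input and return the pilot, and the lower bounds for DML would apply. Our proofs use the assumption only at the observed covariates, with labels equal to the pilot plus or minus one.

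\section{Motivation for SAB}\label{sec:motivation}

\subsection{Desirable conditions for the weights}

Before truncation, $n_1(\hat\tau-\tau)=\sum_i\varphi_i+\Delta$, where $\varphi_i$ is $\varphi$ evaluated at unit $i$ and
\begin{equation}\label{eq:delta}
\Delta=\underbrace{\sum_iu_i(f_{0,i}-\hat f_i)}_{B}-\sum_i(1-D_i)(w_i-\gamma_i)(Y_i-f_{0,i}).
\end{equation}
The second sum has mean zero if each weight is chosen before that unit's outcome is read. The bias comes from $B$, the imbalance in the part of $f_0$ that the pilot missed. For an arbitrary propensity score, DML leaves $B$ of order $nr_f$. We want order $nr_f^2$, without inflating the weights.

\subsection{Building blocks}

Minimax balancing controls $B$ by its supremum over a function class. TFB takes that class to be an ellipsoid about $\hat f$. We instead look for evidence of imbalance by prediction. After reading unit $i$, draw a sign $\xi_i\in\{-1,1\}$ with conditional mean $\kappa u_i$. Given the covariates and the past,
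\begin{equation}\label{eq:drift}
\E(\xi_i\mid\text{covariates, past})=\kappa(1-\pi_i)(\gamma_i-w_i).
\end{equation}
If $w=\gamma$, the signs are fair and independent, so no algorithm can predict them out of sample. If $|B|$ is large, then $f_0-\hat f$ or its negative predicts them, and a learner that competes with $f_0$ must do so too. Using prediction to distinguish structured labels from random ones is a standard link between learning and refutation (Kothari and Livni, 2018). It also underlies classifier tests of balance (Gagnon-Bartsch and Shem-Tov, 2019).

The difficulty is to choose weights that pass such a test. A black-box learner's score need not be convex or even continuous in the labels. Refitting it repeatedly to the same units also lets it memorize their treatments. We avoid both problems with the method of conditional expectations: each weight is chosen against the \emph{average} score over random completions of the signs. This device comes from sequential prediction (Cover, 1965; Cesa-Bianchi and Shamir, 2011; Rakhlin et al., 2012). Choosing forecasts so as to pass a test is the idea of defensive forecasting (Vovk et al., 2005) and of online multicalibration (e.g., Farina and Perdomo, 2026). Kim et al.\ (2022) connect multicalibration to covariate shift, and Deshpande et al.\ (2018) use sequentially chosen weights to debias linear regression.

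\section{Framework for SAB}\label{sec:framework}

\subsection{Auditing the imbalance}\label{sec:audit}

Fix a learner and a \emph{center} $c$, which will be $\hat f$ or $\hat\pi$. We build a score $V(s)\ge0$, called the \emph{audit}, for each sign vector $s\in\{-1,1\}^n$. Throughout, $h_i$ denotes the learner's prediction at $X_i$ minus $c_i$.

In case (a), train on the pairs $(X_i,c_i+s_i)$ for $i$ in a random half $T$. Set
\[
G(s)=\sum_{i\notin T}(2s_ih_i-h_i^2),\qquad Q(s)=G(s)_+^2+G(-s)_+^2 .
\]
Thus $G(s)$ is the held-out improvement in squared error over the center.

In case (b), run the learner through the pairs $(X_i,c_i+s_i)$ in order, and set
\[
L(s)=\prod_{i=1}^n(1+s_i\tanh h_i),\qquad Q(s)=L(s)+L(-s).
\]

In case (c), let $\mathcal T=\{2^{-j}:1\le j\le\lceil\log_2n\rceil\}$. For $t\in\mathcal T$, independently draw uniform indices $I_1,\dots,I_n$, and then independent signs $\zeta_j$ with means $ts_{I_j}$. Train on the pairs $(X_{I_j},c_{I_j}+\zeta_j)$. With $K_i=\sum_{j:I_j=i}\zeta_j$ and $\mu_i=\tanh(K_i\artanh t)$, set
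\[
G_t(s)=\sum_{i=1}^n\Big\{(s_i-\mu_i)h_i-\frac{h_i^2}{4t}\Big\},\qquad Q(s)=\sum_{t\in\mathcal T}\{G_t(s)_+^2+G_t(-s)_+^2\}.
\]
Subtracting $\mu_i$ removes what the learner could gain by memorizing its training labels.

In every case, $V(s)$ is the expectation of $Q(s)$ over this auxiliary randomness and that of the learner. Let $\eps$ be a vector of independent fair signs.

\begin{proposition}[Audits detect imbalance]\label{prop:audit}
Given the covariates, $\E V(\eps)\le16$ for any learner. Under Assumption~\ref{as:learner}, with $d=k_*-c$ and $A=ne+\sum_id_i^2$, every $s$ satisfies
\[
\Big|\sum_is_id_i\Big|\le\sqrt{V(s)}+
\begin{cases}
A/2&\text{in cases (a) and (b)},\\
\min_{t\in\mathcal T}\{A/(2t)+2nt^3\}&\text{in case (c)}.
\end{cases}
\]
\end{proposition}

Appendix~\ref{app:audit} contains the proof. The bound holds for every $s$, so it applies however the signs were generated.

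\subsection{Choosing weights with an outcome learner}

For a score $V$, let $U_i(s_1,\dots,s_i)$ be the average of $V$ over the remaining signs. The effect of the next sign on this average is
\begin{equation}\label{eq:g}
g_i=\tfrac12\{U_i(\xi_1,\dots,\xi_{i-1},1)-U_i(\xi_1,\dots,\xi_{i-1},-1)\}.
\end{equation}
Let $\hat g_i$ approximate $g_i$, and let $\clip_I$ denote projection onto an interval $I$. For $i=1,\dots,n$, set
\begin{equation}\label{eq:sab1}
w_i=\clip_{[0,\Gamma]}(\lambda\kappa\hat g_i),\tag{SAB1}
\end{equation}
then read $D_i$ and draw $\xi_i$. By \eqref{eq:drift}, a larger weight pushes $\xi_i$ toward $-1$. The rule raises the weight when a positive sign would raise the score.

\begin{proposition}[Competing with the true weights]\label{prop:emulate}
Under Assumption~\ref{as:overlap}, for any $\lambda>0$ and any bounded score $V\ge0$, which may depend on the covariates, the weights \eqref{eq:sab1} satisfy
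\[
\lambda\E V(\xi)+\frac12\E\sum_i(1-D_i)w_i^2\le\lambda\E V(\eps)+\frac n2\E[(1-D)\gamma(X)^2]+\lambda\sum_i\E|\hat g_i-g_i| .
\]
\end{proposition}

Appendix~\ref{app:emulate} contains the proof. The left side adds an imbalance penalty to the dispersion of the weights, as TFB's objective does. The first two terms on the right are the value of that same objective at the unknown weights $\gamma$. So the true weights can be matched on any score whatsoever, provided one can average it over random signs.

\paragraph{Implementation.} In case (b), $U_i$ is the sum of the two partial products, so $g_i$ is available exactly. The method makes one pass through the data with two copies of the learner. In cases (a) and (c), let $\hat g_i$ be the mean of $n^6$ independent copies of
\[
\tfrac12\{Q(\xi_1,\dots,\xi_{i-1},1,\eps_{i+1},\dots,\eps_n)-Q(\xi_1,\dots,\xi_{i-1},-1,\eps_{i+1},\dots,\eps_n)\}.
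\]
Since $G\le n/2$ and $G_t\le4tn$, we have $0\le Q\le11n^2$. Therefore, in all three cases,
\begin{equation}\label{eq:mc}
\|\hat g_i-g_i\|\le6/n .
\end{equation}
This uses $O(n^7\log n)$ fits in total. The theorems below concern these implemented weights.

\begin{theorem}[An outcome learner suffices]\label{thm:one}
Suppose Assumptions~\ref{as:overlap} and~\ref{as:pilot} hold, the outcome learner satisfies Assumption~\ref{as:learner}, and $\var(Y\mid X,D=0)\le\sigma^2$. Use \eqref{eq:sab1} with $\lambda=\sqrt n$ and the audit centered at $\hat f$. Then
\[
\sqrt n\,\|\hat\tau-\tau\|\le\Sigma+C\{n^{-1/4}+\sqrt n\,(\delta_f+a_f)\},
\]
where $\Sigma^2=\big\{\E[D(Y-f_0(X)-\tau)^2]+\sigma^2\E[(1-D)\gamma(X)^2]\big\}/p^2$.
\end{theorem}

Appendix~\ref{app:one} contains the proof. The pilot $\hat\pi$ is not used, and the bound is uniform over all propensity scores allowed by Assumption~\ref{as:overlap}. If the conditional variance equals $\sigma^2$, then $\Sigma^2$ is the efficiency bound. So once $\delta_f+a_f=o(n^{-1/2})$, the mean squared error is asymptotically no larger than that of the augmented estimator with the true $f_0$ and $\pi$.

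\subsection{Choosing weights with two learners}

The investigator may not know which of $f_0$ and $\pi$ is easier to learn. We therefore run a second audit $V'$, built from the propensity learner and centered at $\hat\pi$. It monitors an internal sequence of outcome predictions $m_i\in[0,1]$. Let
\[
v_i=(1-D_i)(Y_i-m_i),\qquad\omega_i=\kappa^2/(1-\hat\pi_i)^2 .
\]
After reading unit $i$, draw a second sign $\xi_i'$ with conditional mean $\omega_iv_i$. Define $g_i'$ and $\hat g_i'$ from $V'$ and $\xi'$ as before.

The first audit protects the augmented estimator built from $(w,\hat f)$, and the second protects the one built from $(\hat\gamma,m)$. The running difference between their numerators is
\[
S_i=\sum_{j\le i}\{(m_j-\hat f_j)u_j-(w_j-\hat\gamma_j)v_j\},\qquad S_0=0 .
\]
We keep this difference small, so that both audits protect the same estimate. At step $i$, solve
\begin{equation}\label{eq:sab2}
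\begin{aligned}
w_i&=\clip_{[0,\Gamma]}\big\{\hat\gamma_i+\kappa\hat g_i+\tfrac12\kappa^3S_{i-1}(m_i-\hat f_i)\big\},\\
m_i&=\clip_{[0,1]}\big\{\hat f_i+\omega_i\hat g_i'-\tfrac12\kappa^3S_{i-1}(w_i-\hat\gamma_i)\big\}.
\end{aligned}\tag{SAB2}
\end{equation}
Substituting the second line into the first gives a nonincreasing, continuous, piecewise linear map of $[0,\Gamma]$ into itself. The solution therefore exists, is unique, and can be computed exactly. The estimator is still \eqref{eq:est}.

\begin{theorem}[Either learner suffices]\label{thm:two}
Suppose Assumptions~\ref{as:overlap} and~\ref{as:pilot} hold and both learners satisfy Assumption~\ref{as:learner}. Let
\[
\rho=\min\{r_fr_\pi,\ \delta_f+a_fr_\pi,\ \delta_\pi+a_\pi r_f\}.
\]
With the weights \eqref{eq:sab2}, the remainder in \eqref{eq:delta} satisfies
\[
\frac{\E|\Delta|}n\le C\Big(\rho+\frac{r_f+r_\pi}{\sqrt n}+\frac1n\Big),
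\]
and $\E|\hat\tau-\tau|\le C(n^{-1/2}+\rho)$. If a learner has no guarantee, the same holds with its term deleted from the minimum.
\end{theorem}

\begin{corollary}[Efficient inference]\label{cor}
Suppose also that $r_f+r_\pi\to0$ and $\sqrt n\rho\to0$ in probability, and that $\E\varphi^2$ is bounded away from zero. Then
\[
\frac{\sqrt n\,(\hat\tau-\tau)}{(\E\varphi^2)^{1/2}/p}\overset d\longrightarrow N(0,1).
\]
Substituting $(\hat f,\hat\gamma,\hat\tau)$ into $\varphi$, and $n_1/n$ for $p$, gives a consistent variance estimator. With two-fold cross-fitting, the conclusions hold with $n$ equal to the full sample size.
\end{corollary}

Appendix~\ref{app:two} proves both statements. For example, suppose $a_f=0$ and $e_f+r_f^2=o(n^{-1/2})$ in case (a) or (b). Then Wald intervals are valid and efficient as soon as $\hat\pi$ is consistent, at any rate. For a fixed distribution with Euclidean covariates, nearest neighbors always provides such a $\hat\pi$ (Stone, 1977). The same statement holds with the two functions exchanged. In case (c), the condition becomes $e_f+r_f^2=o(n^{-2/3})$.

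\subsection{Optimality}

In the next result the estimator may know the learners and the pilots, and may use unlimited computation.

\begin{theorem}[Lower bounds]\label{thm:lower}
\leavevmode
\begin{itemize}
\item[(i)] Fix $e_f,a_f,e_\pi,a_\pi\in[0,1/2]$. Put $r_f^2=a_f^2+e_f$, $r_\pi^2=a_\pi^2+e_\pi$, and
\[
\rho_*=\min\{e_f+a_fr_\pi,\ e_\pi+a_\pi r_f\}.
\]
In either case (a) or case (b), there are pilots, learners, and a family of distributions satisfying Assumptions~\ref{as:overlap}--\ref{as:learner} with these error levels, on which every estimator has worst-case expected absolute error at least $c_0(n^{-1/2}+\rho_*)$. Here $c_0>0$ is universal. Conversely, $\rho\le2\rho_*+1/n$, so SAB attains this rate.
\item[(ii)] Fix $b>3/4$. There is a sequence of such problems, with an outcome learner as in case (c), $a_f=0$, and no propensity learner, in which the minimax expected absolute error divided by $n^{-1/2}+(e_f+r_f^2)^b$ tends to infinity.
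\end{itemize}
\end{theorem}

Appendix~\ref{app:lower} contains the proof. Part (i) uses a mixture argument of the kind familiar from sparse regression (Cai and Guo, 2017). Part (ii) combines moment matching for discrete covariates (cf.\ Zeng et al., 2024) with a learner that lowers its risk by memorizing. Memorization is rewarded in case (c), where a test point can repeat a training point, but not in case (a). The gap between the exponents $1$ and $3/4$ is thus a property of the guarantees and not of SAB.

\section{Application: Three families of learners}\label{sec:application}

The following learners satisfy Assumption~\ref{as:learner}(b). For each, averaging the successive predictors over the controls in a pilot sample of size proportional to $n$ gives $\E\|\hat f-f_0\|^2\le C(a_f^2+e_f+1/n)$. This is the usual online-to-batch bound, transferred from the controls to the population by overlap. Similar thresholds are known from methods tailored to particular classes. The point here is that one procedure yields them from the regret bound alone.

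\paragraph{Priors, including priors on trees.} Let $\Pi$ be a prior on countably many functions with values in $[0,1]$. Squared loss is $1/8$-exp-concave when errors are at most $2$. Hence exponential weights has cumulative loss within
\begin{equation}\label{eq:ew}
8\log\{1/\Pi(f_*)\}
\end{equation}
of that of every $f_*$, on every sequence (Cesa-Bianchi and Lugosi, 2006, Section~3.3). Consider a discretized prior on clipped sums of trees in $P$ covariates that charges $O(\log(nP))$ per leaf. If $f_0$ is within $o(n^{-1/2})$ of such a sum with $K$ leaves, Corollary~\ref{cor} applies when $K\log(nP)=o(\sqrt n)$ and $\hat\pi$ is consistent.

\paragraph{Sparse models.} Suppose $f_0$ is a known Lipschitz function of a linear index, with bounded covariates and $s$ bounded nonzero coefficients. Rounding the coefficients in \eqref{eq:ew} gives $a_f=O(1/n)$ and $e_f=O(s\log(nP)/n)$. Thus $s\log(nP)=o(\sqrt n)$ suffices, with no eigenvalue condition on the design. Sparsity of the propensity score serves equally well, provided $\hat f$ is consistent.

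\paragraph{Nonparametric classes.} If a class has sup-norm metric entropy $O(\eta^{-\nu})$ at scale $\eta$, with $0<\nu<2$, there is an online learner with $e=O(n^{-2/(2+\nu)})$ against all of its members (Rakhlin and Sridharan, 2014). This is $o(n^{-1/2})$, so it suffices that either function lie in the class and the other be estimated consistently.

\section{Conclusion}\label{sec:conclusion}

This paper has shown that choosing balancing weights can be reduced to regression. Given a learner with a cross-validated or online guarantee, SAB produces nonnegative weights that remove the first-order effect of its error. Given two learners, it inherits the squared error of the better one. The resulting rates are minimax optimal. This establishes the principle behind TFB for general learners, though by a different algorithm and for the augmented estimator \eqref{eq:est}.

Several limits remain. We assume bounded outcomes and strict one-sided overlap. Assumption~\ref{as:learner} must be established for the learner at hand, and we do not claim it for default software implementations of forests or boosting. Finally, our algorithm for batch learners is polynomial but far too slow for routine use, and only the online version is cheap. We have not studied either version numerically.

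\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Athey, S., Imbens, G. W., and Wager, S. (2018). Approximate residual balancing. \emph{J. R. Stat. Soc. B}, 80:597--623.

Balakrishnan, S., Kennedy, E. H., and Wasserman, L. (2023). The fundamental limits of structure-agnostic functional estimation. arXiv:2305.04116.

Bradic, J., Chernozhukov, V., Newey, W. K., and Zhu, Y. (2019). Minimax semiparametric learning with approximate sparsity. arXiv:1912.12213.

Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: Minimax rates and adaptivity. \emph{Ann. Statist.}, 45:615--646.

Cesa-Bianchi, N. and Lugosi, G. (2006). \emph{Prediction, Learning, and Games}. Cambridge University Press.

Cesa-Bianchi, N. and Shamir, O. (2011). Efficient transductive online learning via randomized rounding. arXiv:1106.2429.

Chernozhukov, V., Chetverikov, D., Demirer, M., Duflo, E., Hansen, C., Newey, W., and Robins, J. (2018). Double/debiased machine learning for treatment and structural parameters. \emph{Econom. J.}, 21:C1--C68.

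Cover, T. M. (1965). Behavior of sequential predictors of binary sequences. \emph{Trans. Fourth Prague Conference on Information Theory}.

Deshpande, Y., Mackey, L., Syrgkanis, V., and Taddy, M. (2018). Accurate inference for adaptive linear models. \emph{ICML}.

Farina, G. and Perdomo, J. C. (2026). An efficient black-box reduction from online learning to multicalibration, and a new route to $\Phi$-regret minimization. arXiv:2604.19592.

Foster, D. J. and Rakhlin, A. (2020). Beyond UCB: Optimal and efficient contextual bandits with regression oracles. \emph{ICML}.

Gagnon-Bartsch, J. and Shem-Tov, Y. (2019). The classification permutation test. \emph{Ann. Appl. Stat.}, 13:1464--1483.

Gu, Y. (2026). Optimal use of a black-box learner in semiparametric estimation. arXiv:2607.21541.

Gu, Y., Yin, Q., Cai, T., and Fan, J. (2026). Optimally taming biases in black-box models for efficient semiparametric estimation. arXiv:2606.06368.

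Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. \emph{Econometrica}, 66:315--331.

Hainmueller, J. (2012). Entropy balancing for causal effects. \emph{Political Analysis}, 20:25--46.

Hirshberg, D. A. and Wager, S. (2021). Augmented minimax linear estimation. \emph{Ann. Statist.}, 49:3206--3227.

Jin, J. and Syrgkanis, V. (2024). Structure-agnostic optimality of doubly robust learning for treatment effect estimation. arXiv:2402.14264.

Jin, Y. and Zubizarreta, J. R. (2025). Cross-balancing for data-informed design and efficient analysis of observational studies. arXiv:2511.15896.

Kallus, N. (2020). Generalized optimal matching methods for causal inference. \emph{J. Mach. Learn. Res.}, 21:1--54.

Kim, M. P., Kern, C., Goldwasser, S., Kreuter, F., and Reingold, O. (2022). Universal adaptability: Target-independent inference that competes with propensity scoring. \emph{PNAS}, 119(4).

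Kothari, P. K. and Livni, R. (2018). Improper learning by refuting. \emph{ITCS}.

Rakhlin, A., Shamir, O., and Sridharan, K. (2012). Relax and randomize: From value to algorithms. \emph{NeurIPS}.

Rakhlin, A. and Sridharan, K. (2014). Online non-parametric regression. \emph{COLT}.

Stone, C. J. (1977). Consistent nonparametric regression. \emph{Ann. Statist.}, 5:595--620.

Vovk, V., Takemura, A., and Shafer, G. (2005). Defensive forecasting. \emph{AISTATS}.

Wainstein, L. and Bai, H. (2022). Targeted Function Balancing: Flexible balancing weights that leverage strategic imbalance to estimate causal effects. arXiv:2203.12179, revised version.

Zeng, Z., Balakrishnan, S., Han, Y., and Kennedy, E. H. (2024). Causal inference with high-dimensional discrete covariates. arXiv:2405.00118.

Zubizarreta, J. R. (2015). Stable weights that balance covariates for estimation with incomplete outcome data. \emph{J. Amer. Statist. Assoc.}, 110:910--922.

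}

\appendix
\section{Proofs}

Let $q_i=1-\pi_i\ge\kappa$. Write $\E_i$ for expectation given all covariates, everything generated before step $i$, and the simulation draws used at step $i$. Thus $w_i$, $m_i$, $g_i$, and $g_i'$ are known under $\E_i$, and
\begin{equation}\label{eq:means}
\E_iu_i=q_i(\gamma_i-w_i),\qquad\E_iv_i=q_i(f_{0,i}-m_i),\qquad|u_i|\le1/\kappa,\qquad|v_i|\le1-D_i .
\end{equation}
A \emph{martingale sum} is a sum whose $i$th term is determined at step $i$ and has $\E_i$-mean zero. Its mean square is the sum of the mean squares of its terms. We abbreviate $U_i(\xi_1,\dots,\xi_i)$ to $U_i$. By \eqref{eq:g},
\begin{equation}\label{eq:inc}
U_i-U_{i-1}=\xi_ig_i,\qquad\E U_0=\E V(\eps),\qquad U_n=V(\xi).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:audit}}\label{app:audit}

Condition on the covariates. Since $V(-s)=V(s)$, it suffices to bound $\sum_is_id_i$ from above. We use two elementary facts. First, the squared error of the prediction $c_i+h$ for the label $c_i+s_i$ is $1-(2s_ih-h^2)$. Second, if $\E\exp\{G/(2t)\}\le1$, then $P(G>x)\le\exp\{-x/(2t)\}$, and so $\E G_+^2\le8t^2$.

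\emph{Case (a).} Take $s=\eps$. Given $T$, the training signs, and the learner's randomness, the $h_i$ are fixed and the held-out signs are fair. Hence
\[
\E\exp(G/2)=\E\prod_{i\notin T}\cosh(h_i)\exp(-h_i^2/2)\le1 ,
\]
which gives $\E V(\eps)\le16$. For fixed $s$, Assumption~\ref{as:learner}(a) gives
\[
\E G(s)\ge\tfrac12\sum_i(2s_id_i-d_i^2)-\tfrac12ne=\sum_is_id_i-A/2 .
\]
Finally, $\E G(s)\le\sqrt{V(s)}$.

\emph{Case (b).} Each $h_i$ depends only on earlier signs, so $\E L(\eps)=1$ and $\E V(\eps)=2$. Also
\[
1+s_i\tanh h_i=\exp(s_ih_i)/\cosh h_i\ge\exp(s_ih_i-h_i^2/2).
\]
Assumption~\ref{as:learner}(b) then gives $\log L(s)\ge\sum_is_id_i-A/2$. Finally, $\log L(s)\le\sqrt{L(s)}\le\sqrt{V(s)}$.

\emph{Case (c).} Take $s=\eps$. Given all $(I_j,\zeta_j)$ and the learner's randomness, the $h_i$ are fixed and the signs $s_i$ are independent. The odds that $s_i=1$ are $\{(1+t)/(1-t)\}^{K_i}$, so $s_i$ has conditional mean $\mu_i$. By Hoeffding's lemma,
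\[
\E\exp\{G_t/(2t)\}\le\E\exp\sum_i\Big(\frac{h_i^2}{8t^2}-\frac{h_i^2}{8t^2}\Big)=1 .
\]
Hence $\E V(\eps)\le16\sum_{t\in\mathcal T}t^2\le16$.

Now fix $s$. The training pairs are independent draws from one distribution, under which a predictor with values $c_i+h_i$ has risk $n^{-1}\sum_i(1-2ts_ih_i+h_i^2)$. Assumption~\ref{as:learner}(c) therefore gives
\[
\E\sum_i\Big(s_ih_i-\frac{h_i^2}{2t}\Big)\ge\sum_is_id_i-\frac A{2t}.
\]
The difference between $G_t(s)$ and the sum on the left is $\sum_i\{h_i^2/(4t)-\mu_ih_i\}\ge-t\sum_i\mu_i^2$. Subadditivity of $\tanh$ gives $|\mu_i|\le t|K_i|$, and
\[
\E\sum_iK_i^2=n+(n-1)t^2\le2n .
\]
Thus $\sqrt{V(s)}\ge\E G_t(s)\ge\sum_is_id_i-A/(2t)-2nt^3$. \hfill$\square$

\subsection{Proof of Proposition~\ref{prop:emulate}}\label{app:emulate}

The weight $w_i$ is the projection of $\lambda\kappa\hat g_i$ onto an interval containing $\gamma_i$. Hence
\[
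\lambda\kappa\hat g_i(\gamma_i-w_i)\le w_i(\gamma_i-w_i)\le\tfrac12(\gamma_i^2-w_i^2).
\]
By \eqref{eq:means}, \eqref{eq:inc}, and $\kappa|\gamma_i-w_i|\le1$,
\[
\lambda\E_i(U_i-U_{i-1})=\lambda\kappa g_iq_i(\gamma_i-w_i)\le\tfrac12q_i(\gamma_i^2-w_i^2)+\lambda|\hat g_i-g_i| .
\]
Take expectations, sum over $i$, and use $\E_i(1-D_i)=q_i$. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:one}}\label{app:one}

We first pass from the signs back to the quantities they encode.

\begin{lemma}\label{lem}
At step $i$, let $y_i\in[-1,1]$ be observed, and then draw a sign $\xi_i$ with conditional mean $y_i$. In the setting of Proposition~\ref{prop:audit}, let $z=e+\|d\|^2+1/n$. Then
\[
\Big\|\sum_iy_id_i\Big\|\le\{\E V(\xi)\}^{1/2}+Cnz^\alpha .
\]
\end{lemma}

\noindent\emph{Proof.} The martingale sum $\sum_i(y_i-\xi_i)d_i$ has norm at most $\sqrt n\|d\|\le nz$. Since $|d|\le1$, we have $\|A\|\le ne+n\|d\|^2+\sqrt n\|d\|\le2nz$. Apply Proposition~\ref{prop:audit} to $s=\xi$. In case (c), take the largest $t\in\mathcal T$ with $t\le z^{1/4}$. Because $1/n\le z\le3$, this $t$ exists and is at least $z^{1/4}/3$. \hfill$\square$

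\medskip
We may assume $\sigma^2\le1/4$ and $n\ge16$. Propositions~\ref{prop:audit} and~\ref{prop:emulate}, with \eqref{eq:mc} and $\lambda=\sqrt n$, give
\begin{equation}\label{eq:two}
\E V(\xi)\le C\sqrt n,\qquad\E\sum_i(1-D_i)w_i^2\le n\E[(1-D)\gamma(X)^2]+44\sqrt n .
\end{equation}
Before truncation, $n_1(\hat\tau-\tau)=T_1-T_0+B$, where
\[
T_1=\sum_iD_i(Y_i-f_{0,i}-\tau),\qquad T_0=\sum_i(1-D_i)w_i(Y_i-f_{0,i}).
\]
The terms of $T_1$ are independent with mean zero, and $T_0$ is a martingale sum. They are uncorrelated. To see this, write $T_1$ as its mean given the covariates plus a martingale sum, and use $D_i(1-D_i)=0$ for terms with the same index. By \eqref{eq:two},
\[
\|T_1-T_0\|\le\sqrt n\,p\Sigma+Cn^{1/4}.
\]

Next, write $f_0-\hat f=(f_0-f_*)+d$ with $d=f_*-\hat f$. The first part contributes at most $na_f/\kappa$ to $\|B\|$. For the second, apply Lemma~\ref{lem} with $y_i=\kappa u_i$. Since $\|d\|\le r_f+a_f$ and $a_f^{2\alpha_f}\le a_f$, we obtain
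\[
\|B\|\le C\{n^{1/4}+n(\delta_f+a_f)\}.
\]
By the Chernoff bound, $n_1\ge np(1-n^{-1/4})$ except with probability at most $\exp(-\kappa\sqrt n/2)$. On that event, $1/n_1\le(1+2n^{-1/4})/(np)$. Off it, $|\hat\tau-\tau|\le2$. Truncation cannot increase the error, and $\Sigma\le C$, so the result follows. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:two} and Corollary~\ref{cor}}\label{app:two}

\emph{Step 1: one inequality controls both audits.} Define the vectors in $\mathbb R^2$
\begin{gather*}
H_i=(w_i-\hat\gamma_i,\ m_i-\hat f_i),\qquad R_i=(\gamma_i-w_i,\ f_{0,i}-m_i),\qquad Z_i=H_i+R_i,\\
F_i=\big(\kappa g_i+\tfrac12\kappa^3S_{i-1}H_{i2},\ \ \omega_ig_i'-\tfrac12\kappa^3S_{i-1}H_{i1}\big).
\end{gather*}
Let $\hat F_i$ be $F_i$ with $\hat g_i,\hat g_i'$ in place of $g_i,g_i'$. Let $\Psi_i=U_i+U_i'+\kappa^3S_i^2/4$, where $U_i'$ is the analogue of $U_i$ for the second audit.

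We have $S_i-S_{i-1}=H_{i2}u_i-H_{i1}v_i$. By \eqref{eq:means} and $q_i\ge\kappa$,
\[
\E_i(S_i-S_{i-1})=q_i(H_{i2}R_{i1}-H_{i1}R_{i2}),\qquad\E_i(S_i-S_{i-1})^2\le2\kappa^{-3}q_i|H_i|^2 .
\]
Together with \eqref{eq:inc}, this gives
\[
\E_i(\Psi_i-\Psi_{i-1})\le q_i\{\langle F_i,R_i\rangle+\tfrac12|H_i|^2\}.
\]
By \eqref{eq:sab2}, $(w_i,m_i)$ is the projection of $(\hat\gamma_i,\hat f_i)+\hat F_i$ onto $[0,\Gamma]\times[0,1]$. This rectangle contains $(\gamma_i,f_{0,i})$, so
\[
\langle\hat F_i,R_i\rangle\le\langle H_i,R_i\rangle=\tfrac12(|Z_i|^2-|H_i|^2-|R_i|^2).
\]
Also $\langle F_i-\hat F_i,R_i\rangle\le|F_i-\hat F_i|^2+|R_i|^2/4$. Therefore
\[
\E_i(\Psi_i-\Psi_{i-1})\le q_i\{\tfrac12|Z_i|^2-\tfrac14|R_i|^2+|F_i-\hat F_i|^2\}.
\]
Now $\E\Psi_0\le32$ by Proposition~\ref{prop:audit}, and $\E|F_i-\hat F_i|^2\le72/n^2$ by \eqref{eq:mc}. The vector $Z_i$ holds the pilot errors, so $\E|Z_i|^2\le r_f^2+\kappa^{-4}r_\pi^2$. Summing over $i$, with $\Omega=1+\sqrt n(r_f+r_\pi)$, yields
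\begin{equation}\label{eq:energy}
\E V(\xi)+\E V'(\xi')+\E S_n^2+\E\sum_i|R_i|^2\le C\Omega^2 .
\end{equation}
This step does not use Assumption~\ref{as:learner}.

\emph{Step 2: imbalance in a fixed function.} Let $y_i$ be $\kappa u_i$ or $\omega_iv_i$. Then $|y_i|\le1$ and $|\E_iy_i|\le|R_i|$. For any fixed function $k$, split $\sum_iy_ik_i$ into a martingale sum and $\sum_ik_i\E_iy_i$. The Cauchy--Schwarz inequality and \eqref{eq:energy} give
\begin{equation}\label{eq:fixed}
\E\Big|\sum_iy_ik_i\Big|\le C\sqrt n\,\|k\|\,\Omega .
\end{equation}

\emph{Step 3: the outcome side.} The second sum in \eqref{eq:delta} is a martingale sum with norm at most $C\Omega$. Applying \eqref{eq:fixed} to $k=f_0-\hat f$ gives
\begin{equation}\label{eq:f1}
\E|\Delta|\le C\{\Omega+nr_f(r_f+r_\pi)\}.
\end{equation}
Suppose now that the outcome learner has its guarantee and $a_f\le r_f$. Apply \eqref{eq:fixed} to $f_0-f_*$, and Lemma~\ref{lem} to $d=f_*-\hat f$, for which $\|d\|\le2r_f$. Since $a_fr_f\le r_f^2\le C\delta_f$,
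\begin{equation}\label{eq:f2}
\E|\Delta|\le C\{\Omega+n(\delta_f+a_fr_\pi)\}.
\end{equation}

\emph{Step 4: the propensity side.} Direct expansion gives
\[
u_i(Y_i-\hat f_i)=\{D_i-(1-D_i)\hat\gamma_i\}(Y_i-m_i)+S_i-S_{i-1}.
\]
Consequently,
\[
\Delta=S_n+\sum_i\{D_i-(1-D_i)\gamma_i\}(f_{0,i}-m_i)+\sum_iv_i(\gamma_i-\hat\gamma_i).
\]
The middle term is a martingale sum. By \eqref{eq:energy}, it and $S_n$ have norm at most $C\Omega$. For the last term, use
\[
\gamma_i-\hat\gamma_i=\kappa^{-2}\omega_i(\pi_i-\hat\pi_i)+\frac{(\pi_i-\hat\pi_i)^2}{(1-\pi_i)(1-\hat\pi_i)^2}.
\]
The quadratic part contributes at most $\kappa^{-3}nr_\pi^2$ to $\E|\Delta|$. The linear part is $\kappa^{-2}\sum_i\omega_iv_i(\pi_i-\hat\pi_i)$. Treat it exactly as $B$ was treated in Step 3, using $y_i=\omega_iv_i$ and the audit $V'$. This proves \eqref{eq:f1} and \eqref{eq:f2} with $f$ and $\pi$ exchanged.

\emph{Step 5: conclusion.} The two versions of \eqref{eq:f1} give $\E|\Delta|\le C(\Omega+nr_fr_\pi)$, because $\min(r_f,r_\pi)(r_f+r_\pi)\le2r_fr_\pi$. If $a_f>r_f$, this bound implies \eqref{eq:f2}, so the restriction $a_f\le r_f$ can be dropped. The same holds for the propensity side. Hence $\E|\Delta|\le C(\Omega+n\rho)$, which is the first claim. The second follows from $\E|\sum_i\varphi_i|\le C\sqrt n$ and $P(n_1<np/2)\le\exp(-\kappa n/8)$.

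\emph{The corollary.} Markov's inequality, applied given the pilot sample, shows that $\Delta=o_P(\sqrt n)$. The $\varphi_i$ are bounded and independent with mean zero, and $n_1/(np)\to1$ in probability. Lyapunov's central limit theorem gives the limit for the untruncated estimator. Truncation is negligible: both $Y-f_0(X)\le1$ and $Y\in[0,1]$ force $\E\varphi^2\le C(1-|\tau|)$ when $\pi$ is bounded away from one on the treated support, so $\tau$ stays away from $\pm1$. Indeed, with $W=Y-f_0(X)$ on the treated, $\var(W\mid D=1)\le1-\tau^2$, while
\[
\E[(1-D)\gamma^2(Y-f_0)^2]\le\Gamma\,\E[Df_0(1-f_0)]\le\Gamma\,\E[D(1-|W|)]\le\Gamma(1-|\tau|).
\]
The plug-in version of $\varphi_i$ is bounded and differs from $\varphi_i$ by at most
\[
C(|\hat f_i-f_{0,i}|+|\hat\pi_i-\pi_i|+|\hat\tau-\tau|),
\]
so the variance estimator is consistent. For cross-fitting, add the numerators of \eqref{eq:est} from the two folds. Each fold's remainder is $o_P(\sqrt n)$, and the same argument applies. \hfill$\square$

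\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Throughout, both pilots equal $1/2$, outcomes are Bernoulli, and treated outcomes have mean $1/2$ unless stated otherwise.

\paragraph{Part (i).} We use two kinds of learner. The constant learner $1/2$ has regret zero against the function $1/2$. By \eqref{eq:ew}, exponential weights over $M$ functions has online regret at most $8(\log M)/n$ against each of them.

The latter also yields a learner for case (a), with regret $16(\log M)/n$. Run it through the training half in random order and average its $n/2$ successive predictors. Given the first $k-1$ pairs, the $k$th pair and any held-out pair have the same distribution. The claim then follows from convexity of the loss and \eqref{eq:ew}.

\emph{A family of distributions.} Fix $\beta_f,\beta_\pi\in[0,1/4]$, and let $\beta$ be their maximum and $N=\lceil\exp(5n\beta^2)\rceil$. Let $X$ be uniform on $\{-1,1\}^N$. Under $P_0$, set $\pi=f_0=1/2$. Under $P_j$, for $1\le j\le N$, set
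\[
\pi(x)=\tfrac12+\beta_\pi x_j,\qquad f_0(x)=\tfrac12+\frac{\beta_fx_j}{2(1-2\beta_\pi x_j)} .
\]
Then $|\pi-1/2|\le\beta_\pi$ and $|f_0-1/2|\le\beta_f$. The ATT is $0$ under $P_0$ and $-2\beta_f\beta_\pi/(1-4\beta_\pi^2)$ under each $P_j$. For one observation,
\[
\frac{dP_j}{dP_0}=1+X_j\ell,\qquad\ell=2\beta_\pi(2D-1)+\beta_f(1-D)(2Y-1).
\]
Under $P_0$, the variable $\ell$ is independent of $X$, with $\E\ell^2=4\beta_\pi^2+\beta_f^2/2\le5\beta^2$. The coordinates $X_j$ are centered and orthonormal, so
\[
\chi^2\Big(\frac1N\sum_jP_j^n,\ P_0^n\Big)=\frac{(1+\E\ell^2)^n-1}N\le1 .
\]
The total variation distance is thus at most $1/2$. By Le Cam's two-point inequality, every estimator has worst-case expected absolute error at least $\beta_f\beta_\pi/2$.

\emph{Meeting the error levels.} The outcome learner can be supplied in either of two ways. If $\beta_f\le a_f$, use the constant learner. If $80\beta^2+18/n\le e_f$, use exponential weights over the $N+1$ candidates for $f_0$, since $\log(N+1)\le5n\beta^2+\log3$. The same two options apply to $\pi$. The pilots are admissible if $\beta_f\le r_f$ and $\beta_\pi\le r_\pi$.

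These conditions are symmetric, so assume $r_f\le r_\pi$. Note that if $\beta^2=x/400$ and $x\ge60/n$, then $80\beta^2+18/n\le x/2$. If also $x\le r_\pi^2$, then either $e_\pi\ge x/2$ or $a_\pi^2\ge x/2$, so one of the two options supplies the propensity learner. We make two choices.
\begin{itemize}
\item If $e_f\ge60/n$, take $x=e_f$ and $\beta_f=\beta_\pi=\sqrt{e_f}/20$, with exponential weights for the outcome. The lower bound is $e_f/800$.
\item If $r_\pi^2\ge60/n$, take $x=r_\pi^2$, $\beta_f=a_f/20$, and $\beta_\pi=r_\pi/20$, with the constant learner for the outcome. The lower bound is $a_fr_\pi/800$.
\end{itemize}
If either proviso fails, the corresponding term is at most $60/n$.

Finally, take $\pi=f_0=1/2$ with constant learners, and let the treated mean be $1/2$ or $1/2+1/(4\sqrt n)$. The same two-point inequality gives the lower bound $1/(16\sqrt n)$. The largest of these three bounds is at least $c_0(n^{-1/2}+e_f+a_fr_\pi)\ge c_0(n^{-1/2}+\rho_*)$.

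For the converse, still with $r_f\le r_\pi$, we have $\delta_f+a_fr_\pi\le2(e_f+a_fr_\pi)+1/n$. Also $r_fr_\pi\le2(e_\pi+a_\pi r_f)$, because either $e_\pi\ge r_\pi^2/2$ or $a_\pi\ge r_\pi/\sqrt2$. Hence $\rho\le2\rho_*+1/n$.

\paragraph{Part (ii).} Fix an integer $J\ge3$ with $b\{1/3-2/(3J)\}>1/4$. For large $n$, let $N=\lceil n^{1+1/J}\rceil$ and $\beta=n^{-1/4}$. Let $X$ be uniform on $N$ cells, and consider all $f_0$ within $\beta$ of $1/2$ and all $\pi$ with values in $[1/4,3/4]$. Then $r_f=\beta$ is a valid pilot error.

\emph{The learner.} Let $\eta=(\beta^2N/n)^{1/3}$, which is at most $1$ for large $n$. In a cell whose first training label is $z$, predict $1/2+\eta(z-1/2)$. In an empty cell, predict $1/2$.

Consider any distribution of pairs, with cell probabilities $p_j$ and mean labels $1/2+\theta_j$. Cell $j$ is nonempty with probability $b_j=1-(1-p_j)^n\ge np_j/(1+np_j)$. Relative to the constant $1/2$, the learner changes the expected risk by at most $9\eta^2/4-2\eta\sum_jp_jb_j\theta_j^2$. Any function within $\beta$ of $1/2$ lowers the risk by at most $2\beta\sum_jp_j|\theta_j|$. Maximizing over each $\theta_j$, the regret is at most
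\[
\frac{9\eta^2}4+\frac{\beta^2}{2\eta}\sum_{j:p_j>0}\frac{p_j}{b_j}\le\frac{9\eta^2}4+\frac{\beta^2}{2\eta}\Big(1+\frac Nn\Big)\le\frac{13}4\eta^2 .
\]
So Assumption~\ref{as:learner}(c) holds with $a_f=0$ and $e_f=O(n^{-1/3+2/(3J)})$. By the choice of $J$, we have $n^{-1/2}+(e_f+r_f^2)^b=o(\beta)$.

\emph{The lower bound.} Choose $J+2$ distinct points in $[1/4,3/4]$. Their Vandermonde matrix is invertible, so there is a signed measure $\nu$ on them with total mass one and $\int q^k\,d\nu=0$ for $1\le k\le J+1$. Draw $q$ from $|\nu|$, normalized to a probability, and let $s$ be the sign of $\nu$ at $q$. Then
\[
\E s=c_J>0,\qquad\E(sq^k)=0\quad(1\le k\le J+1),
\]
where $c_J$ does not depend on $n$. Draw $(q_j,s_j)$ independently for each cell. Under the two priors, set $\pi(j)=1-q_j$ and $f_0(j)=1/2\pm\beta s_j$.

Given the covariates, a cell's likelihood is a product of factors $(1-q)/2$ for treated units and $q\{1/2\pm\beta s(2Y_i-1)\}$ for controls. The two priors differ only in the terms that are odd in $s$. If the cell has at most $J+1$ units, each such term is $s$ times a polynomial in $q$ of degree at most $J+1$ with no constant term, and so has mean zero. The two mixture distributions therefore agree unless some cell has at least $J+2$ units. That event has probability at most $n^{J+2}/N^{J+1}\le n^{-1/J}$.

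On the other hand, the ATT is
\[
\mp\beta\,\frac{\sum_j(1-q_j)s_j}{\sum_j(1-q_j)} ,
\]
and the ratio converges in probability to $c_J/\E(1-q)\ge4c_J/3$. With probability tending to one, the ATT thus has magnitude at least $c_J\beta$, with opposite signs under the two priors. Under one of them, any estimator misses that sign with probability at least $1/2-o(1)$. Its worst-case expected absolute error is therefore at least $c_J\beta/3$ for large $n$. \hfill$\square$

\end{document}
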